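\documentclass[10pt]{article}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\saw}{\operatorname{saw}}
\newcommand{\Err}{\mathrm{Err}}

\title{A three-term Weyl law for the eigenvalues of spatio-spectral limiting operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F,S\subset\R^d$, $d\ge2$, be bounded piecewise smooth domains, not necessarily convex. Let $N_\epsilon(r)$ count the eigenvalues above $\epsilon$ of the operator that limits a function to $F$ in space and to $rS$ in frequency. The theorems of Landau and Sobolev give $N_\epsilon(r)$ up to $o(r^{d-1}\ln r)$. We prove that
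\[
N_\epsilon(r)=(2\pi)^{-d}|F||S|\,r^d+A(\epsilon)\,r^{d-1}\ln r+B(\epsilon)\,r^{d-1}+o(r^{d-1}),
\]
with explicit coefficients, whenever the closed orbits of a billiard on $\partial F\times\partial S$ form a null set. This hypothesis holds for any two analytic convex bodies, and for a cube and a ball. It cannot be omitted: for two cubes the formula is false. The result locates each eigenvalue of the plunge region to within $o(1/\ln r)$, and it shows that the eigenvalues cross $1/2$ at the phase space volume up to $o(r^{d-1})$. The proof reduces the plunge region to the secular equation of a unitary matrix that quantizes the billiard.
\end{abstract}

\section{Introduction}

For bounded measurable sets $F,S\subset\R^d$, let $P_F$ be multiplication by the indicator of $F$, and let $B_S$ be the Fourier multiplier by the indicator of $S$. We study the \emph{spatio-spectral limiting operator} (SSLO)
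\[
T_r=B_{rS}P_FB_{rS},\qquad r\to\infty,
\]
its eigenvalues $\lambda_1\ge\lambda_2\ge\cdots>0$, and the counting function $N_\epsilon(r)=\#\{k:\lambda_k>\epsilon\}$. The trace of $T_r$ is $(2\pi)^{-d}|F||S|r^d$, and Landau \cite{La} proved that $N_\epsilon(r)$ is asymptotic to this number for every $\epsilon\in(0,1)$. The eigenvalues pass from near $1$ to near $0$ over a range of about $r^{d-1}\ln r$ indices, the \emph{plunge region}.

For two intervals, Slepian \cite{Sl} found a quantization rule that resolves the plunge region down to its spacing, which is of order $1/\ln r$. The rule is expressed through
\[
\tau=\frac1{2\pi}\ln\frac{1-\epsilon}{\epsilon},\qquad \gamma(\tau)=\arg\Gamma(\tfrac12+i\tau),\quad \gamma(0)=0 .
\]
To reach the same resolution in dimension $d$, one must count eigenvalues with error $o(r^{d-1})$. We do so here. As for the Laplacian, the outcome at this precision depends on a dynamical system.

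We call a bounded Lipschitz open set $\Omega$ \emph{regular} if it satisfies two conditions.
\begin{itemize}
\item[(R1)] There is a closed set $Z\subset\partial\Omega$ which, for every small $\delta$, is covered by $O(\delta^{2-d})$ balls of radius $\delta$, and $\partial\Omega\setminus Z$ is a $C^\infty$ hypersurface whose unit normal has bounded derivatives of each order.
\item[(R2)] There is $q_0$ such that, in each direction, almost every line meets $\partial\Omega$ at most $2q_0$ times.
\end{itemize}
Smooth convex bodies, Lipschitz polyhedra and domains with analytic boundary are regular.

Let $n(y)$ and $m(\omega)$ be the outer unit normals of $F$ and $S$. On $\partial F\times\partial S$, put
\[
a=|n(y)\cdot m(\omega)|,\qquad d\mu=a\,dy\,d\omega,\qquad M_\pm=\{\pm n\cdot m>0\},\qquad M=M_+\cup M_- .
\]
If $J\subset\R$ is a union of intervals with endpoints $\beta_1<\dots<\beta_{2q}$, define
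\begin{equation}\label{ell}
\sigma_i=(-1)^i,\qquad \ell_i=\prod_{k\ne i}|\beta_i-\beta_k|^{-\sigma_i\sigma_k}.
\end{equation}
Let $\ell_F(y,\omega)$ be this number for the section of $F$ by the line $y+\R m(\omega)$, at the endpoint $y$. Define $\ell_S(y,\omega)$ likewise from the section of $S$ by $\omega+\R n(y)$. For convex domains these are chord lengths.

A \emph{billiard step} starts at $(y,\omega)\in M_+$. It moves $\omega$ parallel to $n(y)$ to any $\omega'$ with $(y,\omega')\in M_-$. It then moves $y$ parallel to $m(\omega')$ to any $y'$ with $(y',\omega')\in M_+$. For convex domains there is no choice, and this is the Minkowski billiard \cite{GT}. If $F$ is convex and $S$ is a ball, it is the ordinary billiard in $F$. The pair $(F,S)$ is \emph{aperiodic} if the points of $M_+$ that lie on closed orbits form a $\mu$-null set.

\begin{theorem}\label{thm1}
Let $d\ge2$ and let $F,S\subset\R^d$ be regular. Set
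\begin{equation}\label{W}
W(\tau,r)=(2\pi)^{-d}r^{d-1}\int_M\big[\tau\ln(r\,a\,\ell_F\ell_S)-\gamma(\tau)\big]\,d\mu ,
\end{equation}
and write
\[
N_\epsilon(r)=(2\pi)^{-d}|F||S|\,r^d+W(\tau,r)+\Err(\epsilon,r).
\]
The following hold as $r\to\infty$, uniformly for $\epsilon$ in compact subsets of $(0,1)$.
\begin{enumerate}
\item If $(F,S)$ is aperiodic, then $\Err(\epsilon,r)=o(r^{d-1})$.
\item In all cases, $|\Err(\epsilon,r)|\le\big(\tfrac14\mu(M)+o(1)\big)(r/2\pi)^{d-1}$.
\end{enumerate}
\end{theorem}

Since $\partial_\tau W$ has order $r^{d-1}\ln r$, part 1 determines individual eigenvalues. If $\lambda_k$ stays in a compact subset of $(0,1)$, then
\[
\lambda_k=\frac1{1+e^{2\pi\tau}}+o\Big(\frac1{\ln r}\Big),\qquad\text{where $\tau=O(1)$ solves}\quad k=\tr T_r+W(\tau,r).
\]
This is a $d$-dimensional form of Slepian's rule. Since $W(0,r)=0$, we also get $N_{1/2}(r)=\tr T_r+o(r^{d-1})$.

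The proof has three parts. We first glue explicit one-dimensional solutions, placed along the normals of $\partial F$ and $\partial S$, into approximate eigenfunctions. The gluing succeeds when a unitary matrix $U(\tau)$ of size about $r^{d-1}$ has the eigenvalue $1$. This gives a lower bound for the number of eigenvalues in each short window. Next, we compute $\tr(T_r-T_r^2)$ to order $r^{d-1}$ and find that the eigenvalues already constructed exhaust it. Finally, aperiodicity makes the eigenphases of $U(\tau)$ equidistribute.

The hypothesis can be verified for the standard examples.

\begin{theorem}\label{thm2}
The pair $(F,S)$ is aperiodic in each of the following cases.
\begin{enumerate}
\item $F$ and $S$ are convex bodies with real-analytic boundaries.
\item $F$ is a convex polytope and $S$ is an ellipsoid.
\item $F=[0,1]^d$, and $S$ is a regular convex body, invariant under the coordinate reflections, whose boundary contains no open piece of a hyperplane.
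\end{enumerate}
\end{theorem}

\begin{remark}
Some hypothesis is necessary. If $F=S=[0,1]^d$, the eigenvalues are products of one-dimensional ones. By \cite{LW,KRD}, one of the latter lies in $[1/3,2/3]$, and at least $cr$ of them exceed $1-1/r$. Hence at least $c'r^{d-1}$ eigenvalues of $T_r$ lie in an interval of length $O(1/r)$, over which $W$ changes by $o(r^{d-1})$. So part 1 of Theorem \ref{thm1} fails for this pair, and the order in part 2 is optimal. When $S$ is a ball, the assertion that every smooth convex $F$ is aperiodic is a case of Ivrii's conjecture \cite{Iv}, which we do not address.
\end{remark}

\subsection{Comparison to previous results}

Non-asymptotic bounds on the plunge region for general domains were obtained in \cite{IM,MRS}. Hughes, Israel and Mayeli \cite{HIM} improved them to $|N_\epsilon(r)-\tr T_r|=O(r^{d-1}\ln^3r)$ at fixed $\epsilon$. The exponent of the logarithm was lowered to $2$ by Kulikov and Dam Larsen \cite{KD}, and to $1$ by Azimifard, Hughes, Israel and Mayeli \cite{AHIM}. These works allow rougher domains and much smaller $\epsilon$ than we do.

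The term of order $r^{d-1}\ln r$ in \eqref{W} is known. It is due to Landau and Widom \cite{LW} for $d=1$. In higher dimensions it was conjectured by Widom \cite{Wi} and proved by Sobolev \cite{So1,So2}, and it was recently extended to sets of finite perimeter \cite{FDSS}. The error in these results is $o(r^{d-1}\ln r)$. The problem of finding further terms, even for traces, is raised in \cite{KD}, where $\tr T_r^2$ is expanded for unions of boxes. For two balls, terms of order $r^{d-1}$ in traces were computed by separation of variables in \cite{SLMS}. We know of no earlier count with error $o(r^{d-1})$ in any dimension $d\ge2$.

Theorem \ref{thm1} is the analogue for SSLOs of the theorems of Duistermaat--Guillemin \cite{DG} and Ivrii \cite{Iv}; see also \cite{SV}, where branching billiards occur. Several ingredients are borrowed. Reducing a spectral problem to a unitary operator on a Poincar\'e section is Bogomolny's idea \cite{Bo}. The solutions in Lemma \ref{oned} are the classical ones for the finite Hilbert transform \cite{KP} and for Wiener--Hopf equations. The picture of one-dimensional modes attached to pairs of boundary points goes back to Widom, and to Swingle \cite{Sw} in physics.

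\subsection{Organization of the paper}
Section \ref{notation} fixes notation. Section \ref{lines} studies line sections of regular domains and computes $\tr(T_r-T_r^2)$. Section \ref{framework} contains the analytic tools, and Section \ref{quasi} constructs the approximate eigenfunctions. Theorem \ref{thm1} is proved in Section \ref{count}, and Theorem \ref{thm2} in Section \ref{examples}.

\section{Notation}\label{notation}

\begin{itemize}
\item Put $h=1/r$, $\Lambda=\ln r$, $P=P_F$ and $Q=B_{rS}$. The operators $PQP$ and $T_r$ have the same nonzero eigenvalues. On $M$, put $L=\ln(r\,a\,\ell_F\ell_S)$. Euler's constant is $\gamma_E$.
\item Put $\lambda=\lambda(\tau)=(1+e^{2\pi\tau})^{-1}$ and $g(\tau)=\lambda(1-\lambda)=(4\cosh^2\pi\tau)^{-1}$. In Sections \ref{framework}--\ref{count} we assume $|\tau|\le\ln\Lambda+1$.
\item We use the small parameters $w=\Lambda^{-A}$ and $\delta=w^5$, where $A$ is a large constant. An exponent written $C_0$ is \emph{independent of $A$}, though it may change from line to line. All other constants, including those in $\lesssim$, may depend on $A$, $F$ and $S$.
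\item A quantity is \emph{moderate} if it is $O(\Lambda^C)$. A smooth function is moderate if each of its derivatives is. An operator is \emph{negligible} if its norm is $O(h^\kappa)$ for some $\kappa>0$.
\item A hat denotes the unitary Fourier transform with kernel $e^{-ix\cdot\xi/h}$, so $Q$ multiplies $\hat u$ by $1_S$. On $\R$ we also use $\check f(v)=(2\pi)^{-1/2}\int e^{-iv\rho}f(\rho)\,d\rho$, and $\Pi$ is the projection onto frequencies $v<0$.
\item Fix an even $\theta\in C_c^\infty(\R)$, equal to $1$ near $0$, with $\int_u^\infty\theta(t)\,dt/t=-\ln u$ for small $u>0$. For $z\in\R^d$, write $\theta(z)=\theta(|z|)$.
\end{itemize}

\section{Line sections of regular domains}\label{lines}

Let $\Omega$ be regular. A line with unit direction $e$ is \emph{$\delta$-good} if every point of $\partial\Omega$ within $\delta^3$ of it has distance at least $\delta$ from $Z$, and has a normal $n$ with $|n\cdot e|\ge\delta$. We call the points where a line meets $\partial\Omega$ its \emph{crossings}.

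\begin{lemma}\label{good}
For all small $\delta$, uniformly in $e$, the lines parallel to $e$ that are not $\delta$-good have measure $O(\delta)$. The crossings of a $\delta$-good line are $c\delta$-separated. A point of such a line at distance $u$ from the crossings has distance at least $c\min(\delta^3,\delta u)$ from $\partial\Omega$.
\end{lemma}
\begin{proof}
By (R1), the $2\delta$-neighborhood of $Z$ projects along $e$ to a set of measure $O(\delta)$. Cover the part of $\partial\Omega$ at distance at least $\delta$ from $Z$ by $O(\delta^{1-d})$ balls of radius $c\delta$. In each ball, $\partial\Omega$ is a graph of bounded curvature. If the ball contains a point with $|n\cdot e|<\delta$, this graph lies within $O(\delta^2)$ of a hyperplane parallel to $e$. The $\delta^3$-neighborhood of its projection then has measure $O(\delta^d)$. Summing gives the first claim. The other two follow because a good line meets nearby graphs at an angle at least $c\delta$.
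\end{proof}

For fixed $\omega$, projection along $m(\omega)$ carries $a\,dy$ locally to Lebesgue measure on lines, with multiplicity at most $2q_0$. The same holds with $F$ and $S$ exchanged. So the points of $M$ at which one of the two lines is not $\delta$-good have $\mu$-measure $O(\delta)$. Elsewhere, $\ln a$, $\ln\ell_F$ and $\ln\ell_S$ are $O(\ln\delta^{-1})$. Hence these functions are integrable, and their integrals over the exceptional set are $O(\delta\ln\delta^{-1})$.

\begin{proposition}\label{variance}
We have
\[
\tr(T_r-T_r^2)=\frac{r^{d-1}}{(2\pi)^{d+1}}\int_M(L+1+\gamma_E)\,d\mu+o(r^{d-1})=\int_\R g(\tau)\,\partial_\tau W(\tau,r)\,d\tau+o(r^{d-1}).
\]
\end{proposition}
\begin{proof}
Put $V_\Omega(z)=|\Omega\setminus(\Omega+z)|$. Slicing parallel to $z$ and using Lemma \ref{good} with $\delta=C|z|$ gives
\begin{equation}\label{cov}
V_\Omega(z)=\tfrac12\int_{\partial\Omega}|n\cdot z|+O(|z|^2).
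\end{equation}
Let $d\pi(z)=(2\pi)^{-d}|\int_Se^{-iz\cdot\xi}d\xi|^2\,dz$. Then $V_S(\zeta)=\int(1-\cos z\cdot\zeta)\,d\pi(z)$, and
\[
\tr(T_r-T_r^2)=\|(1-P)QP\|_{HS}^2=(2\pi)^{-d}r^{d-1}\int rV_F(z/r)\,d\pi(z).
\]
Define $\pi_0$ by $\int\phi\,d\pi_0=\frac1{2\pi}\int_{\partial S}\int_\R\phi(t\,m(\omega))\,t^{-2}\,dt\,d\omega$. Then $\int(1-\cos z\cdot\zeta)\,d\pi_0=\frac12\int_{\partial S}|m\cdot\zeta|$. We claim that, for bounded Lipschitz $\phi$ vanishing near $0$,
\begin{equation}\label{replace}
R\int\phi(z/R)\,d(\pi-\pi_0)(z)=O(R^{-c}),\qquad R\ge1 .
\end{equation}
If $\phi\in C_c^\infty$, Fourier inversion and \eqref{cov} bound the left side by $CR^{-1}$ times the second absolute moment of the Fourier transform of $\phi$. Both measures give mass $O(1/t)$ to $\{|z|>t\}$, since $V_S(\zeta)\lesssim|\zeta|$. So in general we may truncate $\phi$ at radius $R^c$ and mollify at scale $R^{-c}$. This proves \eqref{replace}.

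Let $R=r^{1/2}$. By \eqref{cov}, up to $O(R/r)$, the integral $\int rV_F(z/r)\,d\pi$ is the sum of
\begin{align*}
I_1&=\int(1-\theta(z/R))\,rV_F(z/r)\,d\pi,\\
I_2&=\tfrac12\int_{\partial F}\int|n\cdot z|\,\big(\theta(z/R)-\theta(n\cdot z/R)\big)\,d\pi\,dy,\\
I_3&=\tfrac12\int_{\partial F}\int|n\cdot z|\,\theta(n\cdot z/R)\,d\pi\,dy .
\end{align*}
By \eqref{replace}, we may replace $\pi$ by $\pi_0$ in $I_2$. We may do the same in $I_1$ after splitting it into $O(\ln r)$ dyadic pieces. This gives $I_2=\frac1{2\pi}\int_M\ln a\,d\mu+o(1)$.

For $I_1$ and $I_3$ we slice into lines. Let $J$ be as in \eqref{ell}. Since $V_J''=\sum_{i,k}\sigma_i\sigma_k\delta_{\beta_i-\beta_k}$, two integrations by parts give
\[
\int_0^\infty(1-\theta(t/u))V_J(t)\frac{dt}{t^2}=\frac12\sum_i\Big(1+\ln\frac{\ell_i}u\Big)
\]
when $u$ is small compared with the separation of the endpoints. Also, $\int_0^\infty\theta(t/R)(1-\cos tu)\,dt/t=\ln(Ru)+\gamma_E+O(1/(Ru))$, and $\sum_i\sigma_i=0$. Hence
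\[
\int_0^\infty\theta(t/R)\Big|\sum_i\sigma_ie^{it\beta_i}\Big|^2\frac{dt}t=\sum_i\big(\ln(R\ell_i)+\gamma_E\big)+O\Big(\frac1{R\min_{i\ne k}|\beta_i-\beta_k|}\Big).
\]
Apply the first formula to sections of $F$ parallel to $m(\omega)$, with $u=R/r$. Apply the second to sections of $S$ parallel to $n(y)$, after using Plancherel's theorem in the transverse variables. Lines that are not $r^{-1/4}$-good contribute $o(1)$. We obtain
\[
I_1=\frac1{2\pi}\int_M\Big(1+\ln\frac{r\ell_F}R\Big)d\mu+o(1),\qquad I_3=\frac1{2\pi}\int_M\big(\ln(R\ell_S)+\gamma_E\big)\,d\mu+o(1).
\]
This proves the first equality.

For the second, note that $2\pi\int g\,e^{-i\tau u}d\tau=(u/2)/\sinh(u/2)$, and that $\gamma'$ is the real part of the digamma function at $\frac12+i\tau$. Gauss's integral for that function gives
\[
2\pi\int g\gamma'\,d\tau=\int_0^\infty\Big(\frac{e^{-u}}u-\frac u{4\sinh^2(u/2)}\Big)du=-1-\gamma_E .\qedhere
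\]
\end{proof}

\section{Analytical framework: model solutions, boundary operators and layer potentials}\label{framework}

\subsection{One-dimensional solutions}

Let $J$ be as in \eqref{ell}. For $\alpha\in\C^{2q}$, let $\alpha_\pm\in\C^q$ collect the entries with $\sigma_i=\pm1$. Put
\[
\varphi_i(\rho)=\ell_i^{\,i\sigma_i\tau}\big(\sigma_i(\beta_i-\rho)\big)_+^{-1/2-i\sigma_i\tau},\qquad\tilde\varphi_i=(\Pi-\lambda)\varphi_i .
\]

\begin{lemma}\label{oned}
The function $\tilde\varphi_i$ is supported where $\sigma_i(\rho-\beta_i)\ge0$. There are unitary $q\times q$ matrices $\Omega(J)$ and $\Omega'(J)$, smooth in the endpoints and independent of $\tau$, with the following properties.
\begin{enumerate}
\item If $\alpha_-=\Omega\alpha_+$, there is $\Phi$, linear in $\alpha_+$ and supported in $J$, such that $\tilde\Phi=(\Pi-\lambda)\Phi$ vanishes on $J$. Both functions are smooth off the endpoints, and $\tilde\Phi$ is a symbol of order $-1$ at infinity. On each side of $\beta_i$, both $\Phi-\alpha_i\varphi_i$ and $\tilde\Phi-\alpha_i\tilde\varphi_i$ equal $|\rho-\beta_i|^{1/2-i\sigma_i\tau}$ times a smooth function.
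\item If $\alpha_-=\Omega'\alpha_+$, there is $k(t)$, linear in $\alpha_+$ and supported in $t\le0$, such that $\tilde k=(1_J(hD_t)-\lambda)k$ is supported in $t\ge0$. The function $\hat k(p)$ is independent of $h$, smooth off the endpoints, and a symbol of order $-1$ at infinity. Let
\begin{equation}\label{kj}
k_j(t)=\alpha_j\,e^{-i\sigma_j(\tau\ln(\ell_j/h)-\gamma(\tau))}\,e^{it\beta_j/h}\,(-t)_+^{-1/2-i\sigma_j\tau}.
\end{equation}
On each side of $\beta_j$, the difference $\hat k-\hat k_j$ is $|p-\beta_j|^{1/2+i\sigma_j\tau}$ times a smooth function. If $\sigma_j=1$ and $s>0$, then $\hat k_j(\beta_j+s)=e^{i\pi/4}(1-\lambda)^{1/2}\alpha_js^{-1/2}(s/\ell_j)^{i\tau}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a polynomial $Y$ of degree less than $q$, set $X(z)=Y(z)\prod_k(z-\beta_k)^{-1/2-i\sigma_k\tau}$. This function is holomorphic off $\overline J$ and is $O(1/z)$ at infinity. Its boundary values from above and below satisfy $X_+=-e^{2\pi\tau}X_-$ on $J$. Near $\beta_i$,
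\[
X(z)=\ell_i^{\,i\sigma_i\tau}\big(\sigma_i(z-\beta_i)\big)^{-1/2-i\sigma_i\tau}\big(x_i+O(z-\beta_i)\big),\qquad x_i=\pm Y(\beta_i)\prod_{k\ne i}|\beta_i-\beta_k|^{-1/2},
\]
where the error is holomorphic and the sign depends only on $i$ and $q$. The divided difference of $Y\overline Y$ at the $2q$ endpoints vanishes, which says that $\sum\sigma_i|x_i|^2=0$. Since $Y\mapsto x_+$ is bijective, $x_-$ is a unitary image of $x_+$.

For part 1, take $\Phi=(X_--X_+)/(2i\cosh\pi\tau)$. We have $\Pi(X_--X_+)=X_-$, and $X_-=\lambda(X_--X_+)$ on $J$. The leading coefficient is $\alpha_i=\sigma_ix_i$. The same computation with the single factor $(\sigma_i(z-\beta_i))^{-1/2-i\sigma_i\tau}$ gives the statement on $\tilde\varphi_i$.

For part 2, replace $\tau$ by $-\tau$ in $X$ and take $\hat k=(1-\lambda)^{1/2}X_+$. Then $(1_J-\lambda)X_+=-\lambda X_-$, which gives the two supports. The transform of $(-t)_+^{z-1}$ is $(2\pi h)^{-1/2}\Gamma(z)h^ze^{i\pi z/2}(p+i0)^{-z}$, and $|\Gamma(\frac12+i\tau)|^2=\pi/\cosh\pi\tau$. These identities give \eqref{kj} with $\alpha_j=e^{-i\sigma_j\pi/4}x_j$.
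\end{proof}

\subsection{Operators on the boundaries}

We regard a point $(y,\eta)$ of $T^*\partial F$, with $\eta\perp n(y)$, as the point $y$ together with the line $\eta+\R n(y)$. Let $J_S$ be the section of $S$ by this line, and let $b_j(y,\eta)$ be its endpoints in the coordinate $p=\xi\cdot n(y)$. Its crossings $\omega_j$ give the points $(y,\omega_j)$ of $M$ \emph{over} $(y,\eta)$. Likewise, a point of $T^*\partial S$ is a point $\omega$ together with a line parallel to $m(\omega)$. Its section $J_F$ has endpoints $\beta_i$ in the coordinate $\rho=x\cdot m(\omega)$. We write $\Omega_F=\Omega(J_F)$ and $\Omega_S=\Omega'(J_S)$, and $\varphi_i$ always refers to $J_F$.

Let $M_{ij}\subset M$ be the set where $y$ is the $i$-th crossing of its line and $\omega$ is the $j$-th crossing of its line. There $\sigma_i=\sigma_j=\operatorname{sgn}(n\cdot m)$. Each $M_{ij}$ projects injectively to both cotangent bundles, and $\mu$ corresponds to Liouville measure.

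Call $(y,\eta)$ good if its line meets $S$ and is $\delta$-good, and all the lines $y+\R m(\omega_j)$ are $\delta$-good for $F$. Choose a moderate cutoff $0\le\chi\le1$ on $T^*\partial F$, equal to $1$ on the $\delta^C$-neighborhood of the good points and supported in their $2\delta^C$-neighborhood, with $C$ large. Choose a moderate cutoff $0\le\tilde\chi\le1$ on $T^*\partial S$ that equals $1$ at the points all of whose crossings lie over good points, and such that $\chi=1$ at every point of $M$ over $\operatorname{supp}\tilde\chi$. By Lemma \ref{good}, both cutoffs equal $1$ on $M$ outside a set of measure $O(\delta)$.

Near these supports the labels $i,j$ are locally constant and all geometric quantities are moderate. Symbols defined only there are extended by a wider cutoff, which we suppress. A function on $M_+$ or $M_-$ is regarded as a matrix symbol on either bundle, namely the diagonal matrix of its values over a point. All matrices are padded with zeros to size $q_0$.

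Let $\Op$ be a self-adjoint semiclassical quantization on either boundary. Define
\[
\cU_{ij}[b]\psi(\omega)=(2\pi h)^{(1-d)/2}\int_{\{y:(y,\omega)\in M_{ij}\}}e^{-iy\cdot\omega/h}\,a^{1/2}\chi\,b\,\psi(y)\,dy .
\]
Put $\cU_{ij}=\cU_{ij}[1]$, and let $\cU_\pm:L^2(\partial F;\C^{q_0})\to L^2(\partial S;\C^{q_0})$ be the matrix of the $\cU_{ij}$ with $\sigma_i=\sigma_j=\pm1$.

The mixed Hessian of the phase has determinant $\pm a$. So $\cU_{ij}$ is a Fourier integral operator associated with a canonical graph. Different $M_{ij}$ sharing an index have disjoint images in the corresponding bundle. Stationary phase applies to moderate symbols (see \cite[Chapters 4, 11, 14]{Zw}), and gives
\begin{equation}\label{calc}
\begin{gathered}
\Op(b)\Op(b')=\Op(bb'),\qquad \cU_{ij}[b]=\cU_{ij}\Op(b)=\Op(b)\cU_{ij},\\
\cU_\pm^*\cU_\pm=\Op(\chi^2),\qquad\cU_\pm\cU_\pm^*=\Op(\chi^2).
\end{gathered}
\end{equation}
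These hold up to negligible errors whose Hilbert--Schmidt norm is $O(h^{\kappa+(1-d)/2})$. Moreover $\|\Op b\|\le\sup\|b\|+O(h^\kappa)$. The trace and the squared Hilbert--Schmidt norm of $\Op b$ are $(2\pi h)^{1-d}$ times $\int\tr b+O(h^\kappa)$ and $\int\tr b^*b+O(h^\kappa)$, respectively.

\subsection{Layer potentials}

Given a kernel $K(t;y,\eta)$, define $\cS[K]:L^2(\partial F)\to L^2(\R^d)$ by
\[
\cS[K]\psi(x)=(2\pi h)^{1-d}\iint e^{i(x-y)\cdot\eta/h}\,\chi(y,\eta)\,K\big((x-y)\cdot n(y);y,\eta\big)\,\psi(y)\,d\eta\,dy .
\]
With $\xi=\eta+p\,n(y)$, its Fourier transform is
\begin{equation}\label{Shat}
\widehat{\cS[K]\psi}(\xi)=(2\pi h)^{(1-d)/2}\int_{\partial F}e^{-iy\cdot\xi/h}\,\chi\,\hat K(p;y,\eta)\,\psi(y)\,dy .
\end{equation}
Therefore $Q\cS[K]=\cS[1_{J_S}(hD_t)K]$ exactly.

To a profile $f(\rho)$, which may depend on the point $(y,\omega_j)\in M_{ij}$, we attach the kernel
\[
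K^f_{ij}(t)=e^{itb_j/h}\,a^{-1/2}f(\beta_i+\sigma_it/a).
\]
We set it to zero if $(y,\omega_j)\notin M_{ij}$. It describes a wave of frequency $\omega_j$ carried by the line $y+\R m(\omega_j)$.

We call $K$ \emph{small} if it is a finite sum of terms $e^{itb_j/h}B(t;y,\eta)$ such that, for some $\kappa>0$ and all $k,\alpha$,
\begin{equation}\label{small}
\sum_{l\in\mathbb Z}2^{l/2}\sup_{|t|\sim2^l,\;y,\;\eta}\big|(t\partial_t)^k\partial_\eta^\alpha B\big|=O(h^\kappa).
\end{equation}
The Fourier transform of an $L^2$-normalized bump at scale $2^l$ is an $L^2$-normalized Schwartz function at scale $h2^{-l}$. So \eqref{small} is equivalent to the same condition on $\hat B$ in the variable $s=p-b_j$.

\begin{lemma}\label{norm}
If $K$ is small, then $\cS[K]$ is negligible.
\end{lemma}
\begin{proof}
It suffices to prove $\|\cS[K]\|\lesssim\Lambda^C$ when $\hat B$ is supported in $|s|\sim2^l$ and its derivatives as in \eqref{small} are $O(2^{-l/2})$. We may also restrict $(y,\eta)$ to a patch of diameter $\delta^C$. By \eqref{Shat}, the kernel of $\cS^*\cS$ is
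\[
(2\pi h)^{1-d}\int e^{i(y-y')\cdot\xi/h}\,\overline{\chi\hat B}(s;y,\eta)\,(\chi\hat B)(s';y',\eta')\,d\xi .
\]
Use the coordinates $(s,\eta)$ attached to $y$, and integrate by parts in $\eta$. Since $|(y-y')\cdot n(y)|\lesssim|y-y'|^2$, the $\eta$-gradient of the phase has size comparable to $|y-y'|$. Its higher derivatives are $O(\Lambda^C|y-y'|)$. The coordinates $s$ and $s'$ vanish on the same piece of $\partial S$, so the $\eta$-derivatives of $s'$ are $O(\Lambda^C|s'|)$. The kernel is therefore $O(\Lambda^Ch^{1-d}(1+|y-y'|/h)^{-d})$, and Schur's test applies.
\end{proof}

\begin{lemma}\label{support}
Suppose that $K$ is of one of the following two types.
\begin{enumerate}
\item It is supported in $h^{11/10}\lesssim|t|\lesssim h^{9/10}$, and $|\partial_\eta^\alpha K|\lesssim h^{-C-|\alpha|/5}$.
\item It equals $K_{ij}^f$ and is supported in $|t|\gtrsim h^{9/10}$. The $\eta$-derivatives of $e^{-itb_j/h}K$ are $O(h^{-1})$. The support of $f$ lies between the endpoints adjacent to $\beta_i$, at distance at least $c\delta$ from them.
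\end{enumerate}
If $K$ is supported in $t<0$, then $(1-P)\cS[K]$ is negligible. If $K$ is supported in $t>0$, then $P\cS[K]$ is negligible.
\end{lemma}
\begin{proof}
Write $x-y=z+t\,n(y)$ with $z\perp n(y)$, and integrate by parts in $\eta$.

In case 1, the integral is $O(h^\infty)$, with rapid decay in $z$, unless $|z|\le h^{7/10}$. Over that distance, $\partial F$ departs from its tangent plane by $O(h^{7/5})$, which is $o(|t|)$. So the sign of $t$ decides whether $x\in F$.

In case 2, the phase $z\cdot\eta+tb_j$ is stationary exactly when $x=y+(\sigma_it/a)\,m(\omega_j)$. Split $\eta$ into patches of diameter $\delta^C$. Each integration by parts gains $\Lambda^Ch/|t|$, unless $x$ lies within $\delta^{C'}|t|$ of such a point; we may take $C'$ as large as we like. Only bounded $t$ are relevant in either assertion. By Lemma \ref{good}, these $x$ lie in $F$ if $t<0$ and outside $F$ if $t>0$.
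\end{proof}

\begin{lemma}\label{slice}
Let $R(\rho)$ be a smooth profile with $|\partial_\rho^kR|\lesssim\Lambda^C(1+|\rho|)^{-1-k}$ for each $k$, and with the same bounds for its derivatives along $M_{ij}$. Up to a negligible operator, the Fourier transform of $\cS[K^R_{ij}]\psi$ is supported at the points $\xi=\omega+hv\,m(\omega)$ with $\omega\in\partial S$ and $|v|\le h^{-1/2}$, where it equals
\[
h^{-1/2}\,\cU_{ij}[\check R(v)]\psi(\omega).
\]
\end{lemma}
\begin{proof}
The function $\check R$ and its derivatives under $v\partial_v$ are rapidly decreasing, with at most a logarithmic singularity at $0$. So the part with $|v|\gtrsim h^{-1/2}$ is negligible. A change of variable gives
\[
\hat K^R_{ij}=h^{-1/2}a^{1/2}e^{iv'\beta_i}\check R(v'),\qquad v'=\sigma_ia(p-b_j)/h .
\]
At $\xi=\omega+hv\,m(\omega)$ we have $v'=v(1+O(\Lambda^Chv))$ and $\omega_j=\omega+O(\Lambda^Chv)$. Also $e^{-iy\cdot\xi/h}=e^{-iy\cdot\omega/h}e^{-iv\beta_i}$. Insert these in \eqref{Shat}. For each $v$, the error is $h^{-1/2}\cU_{ij}$ applied to a symbol of size $\Lambda^Ch$ times a square-integrable function of $v$. Now use \eqref{calc} and $d\xi=(1+o(1))\,h\,dv\,d\omega$.
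\end{proof}

\section{Approximate eigenfunctions}\label{quasi}

For $\psi\in L^2(\partial F;\C^{q_0})$, put
\[
\Psi_+=\cU_+\Op\big(e^{-i(\tau L-\gamma)}\big)\psi,\qquad\Psi_-=\cU_-\Op\big(e^{i(\tau L-\gamma)}\Omega_S\big)\psi,
\]
and define the \emph{mismatch}
\begin{equation}\label{mismatch}
\cN(\tau)\psi=\big(\Psi_+-\Op(\tilde\chi)\Psi_+,\ \Psi_--\Op(\tilde\chi\Omega_F)\Psi_+\big).
\end{equation}
Its components are indexed by the endpoints $\beta_i$.

\begin{proposition}\label{qm}
There are operators $\cW(\tau):L^2(\partial F;\C^{q_0})\to\operatorname{ran}P$ such that
\begin{equation}\label{resid}
\|(PQP-\lambda(\tau))\cW(\tau)\psi\|\lesssim\|\cN(\tau)\psi\|+h^\kappa\|\psi\| .
\end{equation}
For each $\tau_0$ there is an operator $\cT$ with $\|\cT\|\lesssim\Lambda^{C_0}$ such that
\begin{equation}\label{test}
\|\cT\cW(\tau)-\Op(\chi^2)\|\lesssim\Lambda w\qquad\text{for }|\tau-\tau_0|\le w .
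\end{equation}
\end{proposition}
\begin{proof}
We construct $u=u_1+u_2$, essentially supported in $F$, and $\tilde u=\tilde u_1+\tilde u_2$, essentially supported outside $F$, and we compare $(Q-\lambda)u$ with $\tilde u$. Quantities that are linear in $\alpha_+$ are treated as row vectors. Put
\[
\theta_i(\rho)=\theta\big((\rho-\beta_i)/\delta^2\big),\qquad R_i=(\Pi-\lambda)(\theta_i\varphi_i)-\theta_i\tilde\varphi_i=[\Pi,\theta_i]\varphi_i .
\]
The commutator has a smooth kernel, so $R_i$ satisfies the hypothesis of Lemma \ref{slice}. Up to a unimodular factor, a translation and a unitary dilation, $R_i$ depends only on $\tau$ and $\sigma_i$. Hence $|\check R_i(v)|$ does not depend on the line, and $\int|\check R_i|^2dv\lesssim1$.

\medskip\noindent\emph{Step 1: the layer along $\partial F$.}
Apply part 2 of Lemma \ref{oned} to $J_S$. By the definition of $L$, the leading terms \eqref{kj} are
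\[
k_j=c_jK_{ij}^{\varphi_i},\qquad c_j=\alpha_je^{-i\sigma_j(\tau L-\gamma)},
\]
where $i$ is determined by $(y,\omega_j)$. The leading terms of $\tilde k$ are $c_jK_{ij}^{\tilde\varphi_i}$. We cut off these slowly decaying tails by setting
\[
K=k-\sum_jc_jK_{ij}^{(1-\theta_i)\varphi_i},\qquad\tilde K=\tilde k-\sum_jc_jK_{ij}^{(1-\theta_i)\tilde\varphi_i},\qquad u_1=\cS[K]\psi,\qquad\tilde u_1=\cS[\tilde K]\psi .
\]
To locate $u_1$, write
\[
K=\theta(t/h^{9/10})\,k+\big(1-\theta(t/h^{9/10})\big)\Big(k-\sum_jk_j\Big)+\big(1-\theta(t/h^{9/10})\big)\sum_jc_jK_{ij}^{\theta_i\varphi_i}.
\]
On $t<0$, the function $k$ is $h^{-1/2}$ times a smooth function of $t/h$, as one sees by deforming the Fourier integral to a contour around $J_S$. So the part of the first term with $|t|\lesssim h^{11/10}$ is small, and the rest is of type 1 in Lemma \ref{support}. By Lemma \ref{oned}, the second term is a sum of factors $e^{itb_j/h}$ times symbols of size $\Lambda^Ch|t|^{-3/2}$, so it is small. The third term is a sum of kernels of type 2. The same decomposition applies to $\tilde K$. Thus $(1-P)u_1$ and $P\tilde u_1$ are $O(h^\kappa)\|\psi\|$.

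The transform of $K_{ij}^{(1-\theta_i)\varphi_i}$ is $O(h^\infty)$, with rapid decay, where $|p-b_j|\ge c\delta$. On this term we may therefore replace $1_{J_S}$ by the indicator of the half-line $\sigma_j(p-b_j)<0$. That multiplier acts on profiles as $\Pi$. Using $(1_{J_S}(hD_t)-\lambda)k=\tilde k$, we get, up to a negligible error,
\begin{equation}\label{res1}
(Q-\lambda)u_1-\tilde u_1=\sum_{i,j}\cS[c_jK_{ij}^{R_i}]\psi .
\end{equation}

\noindent\emph{Step 2: crossing the interior of $F$.}
Apply part 1 of Lemma \ref{oned} to $J_F$, and call its data $\alpha'$. Set
\[
H=\Phi-\sum_i\alpha_i'\theta_i\varphi_i,\qquad\tilde H=\tilde\Phi-\sum_i\alpha_i'\theta_i\tilde\varphi_i .
\]
These functions vanish to order $1/2$ at the endpoints, and $(\Pi-\lambda)H-\tilde H=-\sum_i\alpha_i'R_i$. Choose a moderate partition of unity $\zeta_i$ on $\R$, with $\zeta_i$ supported between the endpoints adjacent to $\beta_i$ and at distance $c\delta$ from them. Define
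\[
u_2=\sum_{i,j}\cS\big[K_{ij}^{\tilde\chi\zeta_iH}\big]\,\cU_{ij}^*\Psi_+,\qquad\tilde u_2=\sum_{i,j}\cS\big[K_{ij}^{\tilde\chi\zeta_i\tilde H}\big]\,\cU_{ij}^*\Psi_+,
\]
where $\cU_{ij}^*$ acts on each component. The parts of these kernels with $|t|\lesssim h^{9/10}$ are small, and the remaining parts are of type 2. So $(1-P)u_2$ and $P\tilde u_2$ are $O(h^\kappa)\|\psi\|$.

Where $|p-b_j|\ge c\delta$, the transform of $K_{ij}^{\tilde\chi\zeta_iH}$ is a symbol of size $\Lambda^Ch|p-b_j|^{-3/2}$. Replacing $1_{J_S}$ by the half-line therefore changes the result by a small kernel; its jumps are at the other endpoints of $J_S$. So, up to a negligible error,
\begin{equation}\label{res2}
(Q-\lambda)u_2-\tilde u_2=\sum_{i,j}\cS\big[K_{ij}^{\tilde\chi R_i'}\big]\cU_{ij}^*\Psi_+,\qquad R_i'=[\Pi,\zeta_i]H-\zeta_i\sum_l\alpha_l'R_l .
\end{equation}
The profiles $R_i'$ satisfy the hypothesis of Lemma \ref{slice}, and $\sum_iR_i'=-\sum_l\alpha_l'R_l$.

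\medskip\noindent\emph{Step 3: cancellation.}
Apply Lemma \ref{slice} and \eqref{calc} on the hypersurface $\xi=\omega+hv\,m(\omega)$. There the transform of \eqref{res1} becomes
\[
h^{-1/2}\sum_i\Op(\check R_i(v))\,(\Psi_+,\Psi_-)_i .
\]
Since $\chi=1$ over $\operatorname{supp}\tilde\chi$, the transform of \eqref{res2} becomes
\[
h^{-1/2}\Op\Big(\tilde\chi\sum_i\check R'_i(v)\Big)\Psi_+=-h^{-1/2}\sum_i\Op(\check R_i(v))\,\big(\Op(\tilde\chi)\Psi_+,\Op(\tilde\chi\Omega_F)\Psi_+\big)_i .
\]
The errors from \eqref{calc} are $O(h^\kappa)$ times square-integrable functions of $v$, because the transforms decay rapidly. The sum of the two expressions is $h^{-1/2}\sum_i\Op(\check R_i(v))(\cN\psi)_i$. Integrating in $v$ gives
\[
\|(Q-\lambda)u-\tilde u\|\lesssim\|\cN\psi\|+h^\kappa\|\psi\| .
\]
Put $\cW(\tau)\psi=Pu$. Then \eqref{resid} follows by applying $P$.

\medskip\noindent\emph{Step 4: recovering $\psi$.}
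Fix $\theta_*\in C_c^\infty(1,2)$ with $\theta_*\ge0$ and $\int\theta_*(s)s^{-1/2}ds=1$. Let $\delta_*=\delta^C$ with $C$ large. For $\sigma_j=1$, define $K_j'$ by
\[
\hat K_j'(b_j+s)=e^{i\pi/4}(1-\lambda(\tau_0))^{-1/2}\delta_*^{-1/2}\,\theta_*(s/\delta_*)\,(s/\ell_S)^{i\tau_0},
\]
and let $\cT$ have components $\cS[K_j']^*$.

The frequencies involved here stay at distance $\delta^{C'}$ from $\partial S$, where all the amplitudes in \eqref{Shat} are moderate. For each kernel $K''$ in use, \eqref{Shat} therefore shows that $\cS[K_j']^*\cS[K'']$ is pseudodifferential, with symbol $\chi^2\int\overline{\hat K_j'}\hat K''\,dp$ up to a negligible error. Taking $K''=K'_j$ gives $\|\cT\|\lesssim(1-\lambda(\tau_0))^{-1/2}\lesssim\Lambda^{C_0}$. Among the terms that make up $u$, only $k$ has a transform larger than $O(\Lambda^Ch)$ at these frequencies. By the last assertions of Lemma \ref{oned},
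\[
\int\overline{\hat K_j'}\,\hat k\,dp=\alpha_j+O(\Lambda w)|\alpha_+| .
\]
This proves \eqref{test}.
\end{proof}

\section{The secular equation and the proof of Theorem \ref{thm1}}\label{count}

\subsection{A unitary transfer matrix}

Write $X\equiv Y$ if $\|X-Y\|_{HS}^2\lesssim\Lambda^{C_0}\delta h^{1-d}$. Regard $\chi$ as a function on $M_+$. Let $E$ be the spectral projection of $\Op\chi$ for $[\frac12,\infty)$, let $\cH$ be its range, and let $\nu=\dim\cH$.

Since $\|\Op\chi-E\|_{HS}\le2\|\Op\chi-(\Op\chi)^2\|_{HS}$, we have $E\equiv\Op\chi\equiv\Op(\chi^2)$. More generally, changing a symbol of size $\Lambda^{C_0}$ on a set of measure $O(\delta)$ does not change the class of its quantization. So the cutoffs may be ignored in calculations modulo $\equiv$. Put
\[
V=\cU_+^*\Op(\tilde\chi\Omega_F^*)\,\cU_-\Op(\Omega_S).
\]
By \eqref{calc} and the unitarity of $\Omega_F$ and $\Omega_S$, we have $EVE\equiv V$ and $V^*V\equiv E$. The polar decomposition of $EVE$ gives a unitary $U_0$ on $\cH$ with $U_0\equiv V$. Define, on $\cH$,
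\begin{gather*}
G_1=\Lambda+E\Op\big(\chi(L-\Lambda)|_{M_+}\big)E,\qquad G_2=\Lambda+E\Op\big(\chi\,\Omega_S^*(L-\Lambda)|_{M_-}\Omega_S\big)E,\\
U(\tau)=e^{-2i\gamma(\tau)}\,e^{i\tau G_1}U_0\,e^{i\tau G_2}.
\end{gather*}
We extend these by zero on $\cH^\perp$. On $\cH$ we have $G_1,G_2=\Lambda+O(\ln\Lambda)$. Duhamel's formula gives $e^{i\tau G_1}\equiv\Op(\chi e^{i\tau L})$ and $e^{i\tau G_2}\equiv\Op(\chi\Omega_S^*e^{i\tau L}\Omega_S)$. Substituting in \eqref{mismatch}, we find
\begin{equation}\label{sec}
\cN(\tau)E\equiv\big(0,\ Y(\tau)(U(\tau)-1)E\big),\qquad Y(\tau)=\Op(\tilde\chi\Omega_F)\,\cU_+\Op\big(e^{-i(\tau L-\gamma)}\big),
\end{equation}
and $\|Y(\tau)\|\lesssim1$.

A \emph{root} is a value of $\tau$ at which $U(\tau)$ has the eigenvalue $1$, counted with multiplicity. Choose continuous eigenphases $\vartheta_1(\tau),\dots,\vartheta_\nu(\tau)$ of $U(\tau)$. Since $-iU^*U'=2\Lambda+O(\ln\Lambda)$, we have
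\begin{equation}\label{speed}
\vartheta_k'(\tau)=2\Lambda+O(\ln\Lambda).
\end{equation}
Let $\saw(\vartheta)=\frac12-\{\vartheta/2\pi\}$, and put
\[
s(\tau)=\sum_k\saw(\vartheta_k(\tau)),\qquad \mathfrak n(\tau)=\frac{\tau\tr(G_1+G_2)-2\nu\gamma(\tau)}{2\pi}+s(\tau).
\]
Taking the determinant of $U$ shows that $\mathfrak n$ is a step function whose jumps count the roots. We write $\mathfrak n(I)$ for the number of roots in $I$.

Up to errors $O(\Lambda^{C_0}\delta^{1/2}h^{1-d})$, we have $2\nu=(2\pi h)^{1-d}\mu(M)$ and $\tr(G_1+G_2)=(2\pi h)^{1-d}\int_ML\,d\mu$. For $A$ large, it follows that
\begin{equation}\label{nW}
\mathfrak n(\tau)=W(\tau,r)+s(\tau)+o(r^{d-1}),\qquad|s(\tau)|\le\nu/2 .
\end{equation}
By \eqref{speed}, each term of $s$ has a primitive of size $O(\ln\Lambda/\Lambda)$ on every interval of length $1$. Hence
\begin{equation}\label{avg}
\int_{|\tau|\le\ln\Lambda}\phi(\tau)s(\tau)\,d\tau=o(r^{d-1})\qquad\text{for }\phi=g'\text{ and for }\phi=\lambda' .
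\end{equation}

\subsection{From roots to eigenvalues}

Write $\lambda_k=\lambda(\tau_k)$, and let $N$ be the counting measure of the $\tau_k$. Cover $[-\ln\Lambda,\ln\Lambda]$ by consecutive windows $I=(\tau_0,\tau_0+w]$. There are $O(h^{1-d}\Lambda\ln\Lambda)$ roots in all. By averaging over the position of the grid, we may arrange that only $o(r^{d-1})$ of them lie within $2w\Lambda^{-3}$ of a grid point.

\begin{lemma}\label{lower}
If $A$ is large enough, then $\sum_I(\mathfrak n(I)-N(I))_+=o(r^{d-1})$.
\end{lemma}
\begin{proof}
Fix $I$. Let $\tilde U$ be obtained from $U$ by replacing $\gamma$ with its tangent line at $\tau_0$. This moves the eigenphases by $O(w^2)$. By \eqref{speed}, each root in $I$ at distance more than $2w\Lambda^{-3}$ from the ends gives a root $\tilde\tau_l$ of $\tilde U$ at distance more than $w\Lambda^{-3}$ from them. Let $n_I$ be the number of these roots.

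We first choose well-conditioned vectors $\psi_l\in\cH$ with $\tilde U(\tilde\tau_l)\psi_l=\psi_l$. Write $\tilde U(\tau)=e^{i\tau G_1'}U_0'e^{i\tau G_2'}$, where $G_k'=G_k-\gamma'(\tau_0)$ and $U_0'$ is a unimodular multiple of $U_0$. Let $G(t)=G_1'$ for $t<0$ and $G(t)=G_2'$ for $t>0$. The operator $-iG(t)^{-1}\partial_t$, with the boundary condition $f(-1)=U_0'f(1)$, is self-adjoint for the norm $\|f\|_G^2=\int_{-1}^1\langle Gf,f\rangle\,dt$. Its eigenvalues are the roots of $\tilde U$, with eigenfunctions $e^{it\tau G}\psi$.

Take orthonormal eigenfunctions $f_l$ for the $\tilde\tau_l$. For $f$ in their span, the derivative of $e^{-it\tau_0G}f$ has $L^2$ norm $O(\Lambda w)\|f\|_{L^2}$. So $\Lambda\|f(0)\|^2$ is comparable to $\|f\|_G^2$. The vectors $\psi_l=\Lambda^{1/2}f_l(0)$ therefore satisfy
\begin{equation}\label{riesz}
c\sum|z_l|^2\le\Big\|\sum z_l\psi_l\Big\|^2\le C\sum|z_l|^2\qquad\text{for all }z\in\C^{n_I}.
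\end{equation}
In particular, $\sum_l\|X\psi_l\|^2\lesssim\|X\|_{HS}^2$ for every operator $X$.

Round $\tilde\tau_l$ to a point $\tau_l'$ of a $w^2$-net of $I$ with $O(1/w)$ points, and put $u_l=\cW(\tau_l')\psi_l$. We have $\|(U(\tau_l')-1)\psi_l\|\lesssim\Lambda w^2$. Apply \eqref{resid}, and apply \eqref{sec} at each point of the net. This gives
\[
\sum_l\|(PQP-\lambda(\tau_l'))u_l\|^2\lesssim\Lambda^{C_0}\big(w^4n_I+w^{-1}\delta h^{1-d}\big).
\]
Let $E_I$ be the spectral projection of $PQP$ for $\lambda(I)$. The distance from $\lambda(\tau_l')$ to the complement of $\lambda(I)$ is at least $\Lambda^{-C_0}w$. The spectral theorem, \eqref{test} and $\Op(\chi^2)\equiv E$ then yield
\[
\sum_l\|\cT E_Iu_l-\psi_l\|^2\lesssim\Lambda^{C_0}\big(w^2n_I+w^{-3}\delta h^{1-d}\big)=:e_I .
\]
The map $z\mapsto\sum z_l\cT E_Iu_l$ has rank at most $N(I)$. It differs from the map in \eqref{riesz}, all of whose singular values are at least $c^{1/2}$, by an operator of squared Hilbert--Schmidt norm $O(e_I)$. Hence $N(I)\ge n_I-O(e_I)$.

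There are $O(w^{-1}\ln\Lambda)$ windows, and $\delta=w^5$. So $\sum_Ie_I\lesssim\Lambda^{C_0}w\,h^{1-d}$. Since $C_0$ does not depend on $A$, this is $o(r^{d-1})$ for $A$ large.
\end{proof}

We now fix $A$, and show that there are essentially no other eigenvalues.

\begin{proposition}\label{exact}
Uniformly over grid points $\tau$ in a bounded set,
\[
\#\{k:\tau_k\le\tau\}=\tr T_r+W(\tau,r)+s(\tau)+o(r^{d-1}).
\]
\end{proposition}
\begin{proof}
Let $\mathcal I$ be the union of the windows. Outside $\mathcal I$ we have $g\le\Lambda^{-2\pi}$. Integration by parts, \eqref{nW}, \eqref{avg} and Proposition \ref{variance} give
\[
\int_{\mathcal I}g\,d\mathfrak n=\tr(T_r-T_r^2)+o(r^{d-1})=\int_\R g\,dN+o(r^{d-1}).
\]
On each window $I$, the function $g$ equals a constant $g_I$ up to a factor $1+O(w)$. Therefore
\[
\sum_Ig_I\big(N(I)-\mathfrak n(I)\big)+\int_{\R\setminus\mathcal I}g\,dN=o(r^{d-1}).
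\]
By Lemma \ref{lower}, the negative terms here sum to $o(r^{d-1})$. Consequently
\begin{equation}\label{TV}
\sum_Ig_I\,|N(I)-\mathfrak n(I)|+\int_{\R\setminus\mathcal I}g\,dN=o(r^{d-1}).
\end{equation}

Let $\tau_*$ be a grid point in the given bounded set, and put $\phi=\lambda-1_{(-\infty,\tau_*]}$. Then $|\phi|\lesssim g$, and $\phi$ is constant on each window up to a factor $1+O(w)$. By \eqref{TV} and integration by parts,
\[
\tr T_r-\#\{k:\tau_k\le\tau_*\}=\int\phi\,dN=\int_{\mathcal I}\phi\,d\mathfrak n+o(r^{d-1})=-\mathfrak n(\tau_*)-\int_{\mathcal I}\lambda'\,\mathfrak n\,d\tau+o(r^{d-1}).
\]
The last integral is $o(r^{d-1})$, by \eqref{nW} and \eqref{avg}, because $\lambda'$ is even and $W$ is odd. Now apply \eqref{nW} at $\tau_*$.
\end{proof}

We have $N_\epsilon(r)=\#\{k:\tau_k<\tau\}$, which lies between the counts at the two neighboring grid points. Across a window, $W$ changes by $o(r^{d-1})$. So part 2 of Theorem \ref{thm1} follows from Proposition \ref{exact} and the bound $|s|\le\nu/2$. Part 1 follows from the next lemma.

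\subsection{Equidistribution of the eigenphases}

\begin{lemma}
If $(F,S)$ is aperiodic, then $s(\tau)=o(r^{d-1})$, uniformly for bounded $\tau$.
\end{lemma}
\begin{proof}
By Weyl's criterion, it suffices to show that $\tr U(\tau)^j=o(\nu)$ for each fixed $j\ge1$. We have
\[
U(\tau)\equiv e^{-2i\gamma}\Op(\chi e^{i\tau L})\,V\,\Op(\chi\Omega_S^*e^{i\tau L}\Omega_S).
\]
By \eqref{calc}, the right side propagates supports by one billiard step. Indeed, $\Omega_S$ passes from $(y,\omega)\in M_+$ to the points $(y,\omega')\in M_-$, and $\Omega_F^*$ passes from there to the points $(y',\omega')\in M_+$.

For almost every point of $M_+$, all lines used by its $j$-step orbits are $\delta_0$-good for some $\delta_0>0$. These orbits are then finite in number and depend continuously on the point. By aperiodicity, for almost every point none of them is closed. Such a point has a neighborhood $O$ with no $j$-step orbit from $O$ to $O$.

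Let $b,b'\in C_c^\infty(O)$ be independent of $h$, with $b'=1$ near $\operatorname{supp}b$. Then $\Op(b')U^j\Op(b)\equiv0$ and $\Op(b)\Op(b')\equiv\Op(b)$. Since $U^j$ has rank $\nu$, it follows that $\tr(U^j\Op b)=o(\nu)$.

Given $\varepsilon>0$, choose finitely many such functions $b_l$ with $\|1-\sum b_l\|_{L^2(M_+,\mu)}\le\varepsilon$. Then
\[
|\tr U^j|\le o(\nu)+\nu^{1/2}\Big\|E-\sum_l\Op b_l\Big\|_{HS}\lesssim(\varepsilon+o(1))\,\nu .
\]
Let $r\to\infty$, and then $\varepsilon\to0$.
\end{proof}

This completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}\label{examples}

In each case both domains are convex, so the billiard is a map.

\medskip\noindent\emph{Proof of 1.}
We adapt the usual argument for analytic billiards (see \cite{SV}). Both bodies are strictly convex. The Gauss maps identify $M_+$ with the set of pairs of unit vectors with positive inner product, which is connected. The billiard map is real-analytic on $M_+$. If its points of period $j$ had positive measure, its $j$-th iterate would be the identity.

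By strict convexity, the map extends continuously to the closure of $M_+$ and fixes each point $(y_0,\omega_0)$ with $a=0$. An orbit starting close enough to such a point remains close to it for $j$ steps. Each step then moves $y$ by a positive multiple of a vector close to $m(\omega_0)$. Such an orbit cannot close, which is a contradiction.

\medskip\noindent\emph{Proof of 2.}
Aperiodicity is preserved by translations and by the changes of variable $(x,\xi)\mapsto(Bx,B^{-T}\xi)$. So we may take $S$ to be a ball, and we have the ordinary billiard in $F$. Fix a finite sequence of faces, and let $x\mapsto Ox+z$ be the product of the corresponding reflections. Unfolding a closed orbit with initial point $y$ and direction $e$ gives $Oe=e$ and $Oy+z=y+te$ with $t>0$. If $O$ is not the identity, then $e$ lies in a proper subspace. Otherwise, $e$ is parallel to $z\ne0$. There are countably many sequences of faces, so the directions of closed orbits form a null set.

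\medskip\noindent\emph{Proof of 3.}
The normal $n(y)$ is a coordinate direction. By symmetry, a billiard step reflects $\omega$, and hence $m(\omega)$, in that coordinate. So $y$ follows the ordinary billiard in the cube with direction $m(\omega)$. Closed orbits require this direction to be rational. For each fixed direction, the points $\omega$ with that normal lie in a face of $S$, which is a null set by hypothesis. \qed

\begin{thebibliography}{SLMS}
\bibitem[AHIM]{AHIM} R. Azimifard, K. Hughes, A. Israel and A. Mayeli, Plunge bounds for Fourier concentration on Minkowski regular domains, arXiv:2612.33822.
\bibitem[Bo]{Bo} E. B. Bogomolny, Semiclassical quantization of multidimensional systems, \emph{Nonlinearity} 5 (1992).
\bibitem[DG]{DG} J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29 (1975).
\bibitem[FDSS]{FDSS} S. Fournais, M. Dam Larsen, R. Seiringer and J. P. Solovej, The Widom conjecture with optimal regularity assumptions, Chapter 3 of M. Dam Larsen's PhD thesis, University of Copenhagen, 2026.
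\bibitem[GT]{GT} E. Gutkin and S. Tabachnikov, Billiards in Finsler and Minkowski geometries, \emph{J. Geom. Phys.} 40 (2002).
\bibitem[HIM]{HIM} K. Hughes, A. Israel and A. Mayeli, On the eigenvalue distribution of spatio-spectral limiting operators in higher dimensions, II, \emph{J. Fourier Anal. Appl.} 31 (2025); arXiv:2403.13092.
\bibitem[IM]{IM} A. Israel and A. Mayeli, On the eigenvalue distribution of spatio-spectral limiting operators in higher dimensions, \emph{Appl. Comput. Harmon. Anal.} 70 (2024).
\bibitem[Iv]{Iv} V. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, \emph{Funct. Anal. Appl.} 14 (1980).
\bibitem[KD]{KD} A. Kulikov and M. Dam Larsen, Sharp estimates for eigenvalues of localization operators with applications to area laws, arXiv:2603.23832.
\bibitem[KP]{KP} W. Koppelman and J. D. Pincus, Spectral representations for finite Hilbert transformations, \emph{Math. Z.} 71 (1959).
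\bibitem[KRD]{KRD} S. Karnik, J. Romberg and M. A. Davenport, Improved bounds for the eigenvalues of prolate spheroidal wave functions and discrete prolate spheroidal sequences, \emph{Appl. Comput. Harmon. Anal.} 55 (2021).
\bibitem[La]{La} H. J. Landau, On Szeg\H{o}'s eigenvalue distribution theorem and non-Hermitian kernels, \emph{J. Anal. Math.} 28 (1975).
\bibitem[LW]{LW} H. J. Landau and H. Widom, Eigenvalue distribution of time and frequency limiting, \emph{J. Math. Anal. Appl.} 77 (1980).
\bibitem[MRS]{MRS} F. Marceca, J. L. Romero and M. Speckbacher, Eigenvalue estimates for Fourier concentration operators on two domains, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem[Sl]{Sl} D. Slepian, Some asymptotic expansions for prolate spheroidal wave functions, \emph{J. Math. and Phys.} 44 (1965).
\bibitem[SLMS]{SLMS} N. R. Smith, P. Le Doussal, S. N. Majumdar and G. Schehr, Counting statistics for non-interacting fermions in a $d$-dimensional potential, arXiv:2008.01045.
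\bibitem[So1]{So1} A. V. Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, \emph{Mem. Amer. Math. Soc.} 222 (2013).
\bibitem[So2]{So2} A. V. Sobolev, Wiener--Hopf operators in higher dimensions: the Widom conjecture for piece-wise smooth domains, \emph{Integral Equations Operator Theory} 81 (2015).
\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.
\bibitem[Sw]{Sw} B. Swingle, Entanglement entropy and the Fermi surface, \emph{Phys. Rev. Lett.} 105 (2010).
\bibitem[Wi]{Wi} H. Widom, On a class of integral operators with discontinuous symbol, in \emph{Toeplitz Centennial}, Birkh\"auser, 1982.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
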